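\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=20mm,right=20mm,top=25mm,bottom=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\Ki}{\mathcal{K}}
\newcommand{\Si}{\mathcal{S}}
\newcommand{\Ni}{\mathcal{N}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\underline{Step #1}:}}
\newcommand{\case}[1]{\medskip\noindent\underline{Case #1}:}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

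\title{On Type II Blowup for the Fully Parabolic Keller--Segel System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct type II blowup for the fully parabolic Keller--Segel system
$u_t=\Delta u-\nabla\cdot(u^k\nabla v)$, $\tau v_t=\Delta v-\alpha v+u$
in an arbitrary smooth bounded domain of $\R^d$, for all $\tau>0$ and $\alpha\ge0$, provided $d>2+4/k+4/\sqrt k$. This range contains the classical model $k=1$ for $d\ge11$, and every dimension $d\ge3$ when $k$ is large. The mass, a finite set of blowup points, and a quantized rate at each point can be prescribed. Near a blowup point $x_i$,
\[
u(x,t)\sim\frac1{\lam_i(t)^{2/k}}\,Q\left(\frac{|x-x_i|}{\lam_i(t)}\right),\qquad
\lam_i(t)=c_i(T-t)^{l_i/\kappa},
\]
where $Q$ is a regular stationary state, $\kappa=\kappa(d,k)$ is explicit, and $l_i>\kappa/2$ is any integer. The final profile is asymptotic to the singular stationary state, which is $2(d-2)|x-x_i|^{-2}$ for $k=1$. If all $l_i$ are even, the solution continues past $T$ with the same mass and is smooth again immediately. The proof uses neither symmetry nor a comparison principle. It rests on a generalized-kernel expansion at the singular state and on Liouville theorems derived from the second variation of the free energy.
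\end{abstract}

\section{Introduction}

\subsection{Problem setup}
Let $\Omega\subset\R^d$, $d\ge3$, be a smooth bounded domain, and let $k>0$, $\tau>0$, $\alpha\ge0$. We consider
\begin{equation}\label{KS}
\left\{\begin{aligned}
&\partial_tu=\Delta u-\nabla\cdot(u^k\nabla v)&&\text{in }\Omega,\\
&\tau\partial_tv=\Delta v-\alpha v+u&&\text{in }\Omega,\\
&\partial_\nu u=\partial_\nu v=0&&\text{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
with positive initial data $(u_0,v_0)$. The unknowns are a cell density $u$ and a signal concentration $v$, and the mass $\int_\Omega u$ is conserved. The case $k=1$ is the classical model \cite{KS}; power sensitivities are studied, for example, in \cite{HW,MSou}.

Apart from the domain and the term $\alpha v$, the system is invariant under
\[
(u,v)\mapsto(\lam^{-\theta}u,\lam^{2-\theta}v)\left(\frac x\lam,\frac t{\lam^2}\right),\qquad\theta=\frac2k .
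\]
Accordingly, blowup at time $T$ is called type I if $(T-t)^{1/k}\|u(t)\|_{L^\infty}$ stays bounded, and type II if it does not.

Put $H(u)=\int_1^us^{-k}ds$. The flux $\nabla u-u^k\nabla v$ vanishes when $v=H(u)$. For $\alpha=0$ this gives a regular radial stationary state $(Q,V)$ on $\R^d$,
\begin{equation}\label{Q}
V=H(Q),\qquad\Delta V+Q=0,\qquad Q(0)=1,\quad Q'(0)=0,
\end{equation}
and a singular one,
\begin{equation}\label{Ustar}
U_*=A^{1/k}r^{-\theta},\qquad V_*=H(U_*),\qquad A=\theta(d-\theta).
\end{equation}
Throughout the paper we assume the Joseph--Lundgren type condition
\begin{equation}\label{JL}
d>2+\frac4k+\frac4{\sqrt k}.
\end{equation}
It is equivalent to $\theta<(d-2)/2$ together with $A<(d-2)^2/4$. Thus the potential $U_*^k=Ar^{-2}$ lies strictly below the Hardy potential. The rates are expressed through
\begin{equation}\label{gamma}
\gamma=\frac{d-2-\sqrt{(d-2)^2-4A}}2,\qquad\kappa=\gamma+2-\theta .
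\end{equation}

\subsection{Background and related work}

\paragraph{Blowup for the fully parabolic system.}
For $k=1$ and $d=2$, blowup solutions with precise asymptotics were obtained by Herrero--Vel\'azquez \cite{HV97} and Schweyer \cite{Sch}. For $d\ge3$, Winkler \cite{W13} proved that radial solutions of any mass can blow up in a ball. He also showed that such data are dense among radial data in $L^p\times W^{1,2}$, $p<2d/(d+2)$. Extensions to nonlinear sensitivities and a sharper energy criterion are given in \cite{CS,CF,LinZhang}. These proofs are radial and indirect, and they do not identify a rate or a profile. Mizoguchi--Souplet \cite{MSou} established lower bounds at blowup points, and Winkler \cite{W20} obtained a power upper bound for radial final profiles and a generalized continuation. To our knowledge, the rate and the profile have not been determined for any blowup solution of \eqref{KS} in dimension $d\ge3$. In particular, the existence of type II blowup has been open. See \cite{HeiW} for a recent account of how much less is known here than for the parabolic--elliptic simplification.

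\paragraph{Type II blowup above the Joseph--Lundgren threshold.}
For $\tau=0$, the radial problem reduces to a scalar equation for the mass in a ball. In that setting, with $k=1$ and $d\ge11$, Mizoguchi--Senba \cite{MSen} constructed type II solutions. Hou--Qin--Song--Wang \cite{HQSW} obtained the rates $(T-t)^{l/\gamma}$, $l\ge2$, with their radial codimensional stability. For $\tau=\alpha=0$ and $k\ge1$, Xiong--Zhou--Mu \cite{XZM} proved that radially nonincreasing blowup in $\R^d$ is of type I when $3\le d<2+4/k+4/\sqrt k$. Up to the endpoint, this is the complement of \eqref{JL}. For $\tau>0$ there is no scalar reduction. Moreover, $\tau\partial_tv$ has the same size as $\Delta v$ at the parabolic scale, where the rate is selected.

Quantized rates of this kind were discovered by Herrero--Vel\'azquez \cite{HV94} for the semilinear heat equation, and Collot \cite{Col} constructed them for that equation on general domains. Generalized-kernel expansions governed by the tail of a stationary state are used in \cite{MRR,Col,HQSW}; our approximate profile contains such an expansion. The derivation of weighted supremum estimates from Liouville theorems is a technique from geometric flows \cite{BK,Sto,StoSu}. Showing that ancient solutions are polynomial in time by iterated energy inequalities is the approach of Colding--Minicozzi \cite{CM} for the heat equation. Immediate regularization after blowup is known for scalar supercritical equations \cite{GV,FMP}.

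\subsection{Main result}
Write $Q_\lam(r)=\lam^{-\theta}Q(r/\lam)$ and $V_\lam=H(Q_\lam)$.

\begin{theorem}[Type II blowup for \eqref{KS}]\label{main}
Assume \eqref{JL}, $\tau>0$ and $\alpha\ge0$. Fix distinct points $x_1,\dots,x_N\in\Omega$, integers $l_i>\kappa/2$ and constants $c_i>0$. Let $\bar u,\bar v\in C^\infty(\overline\Omega)$ be positive and satisfy the Neumann condition. Let
\[
\varepsilon>0,\qquad1\le p<\frac d\theta,\qquad1\le q<\frac d{\max\{1,\theta-1\}}.
\]
Then for every sufficiently small $T>0$ there are smooth positive data $(u_0,v_0)$ with
\begin{equation}\label{close}
\int_\Omega u_0=\int_\Omega\bar u,\qquad\|u_0-\bar u\|_{L^p}+\|v_0-\bar v\|_{W^{1,q}}<\varepsilon,
\end{equation}
whose classical solution blows up at time $T$, exactly at $x_1,\dots,x_N$. Set $r=|x-x_i|$ and $\lam_i(t)=c_i|T-t|^{l_i/\kappa}$. For some $\delta_*>0$, uniformly for $x$ near $x_i$ and $0\le t<T$,
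\begin{equation}\label{asymp}
\left|\frac{u}{Q_{\lam_i}(r)}-1\right|+(r+\lam_i)^{\theta-1}\bigl|\nabla v-\nabla V_{\lam_i}(r)\bigr|\lesssim\bigl(r+\sqrt{|T-t|}\bigr)^{\delta_*}.
\end{equation}
In addition, the following hold.
\begin{enumerate}
\item[(i)] The maximum of $u(t)$ near $x_i$ is $\lam_i(t)^{-\theta}(1+o(1))$, so the blowup is of type II at each $x_i$. The solution extends smoothly to $t=T$ away from these points, and
\[
u(x,T)=A^{1/k}|x-x_i|^{-2/k}\bigl(1+O(|x-x_i|^{\delta_*})\bigr).
\]
\item[(ii)] The regime has finite codimension. There is a finite-dimensional space of smooth pairs with the following property. If $Z_0$ is smooth, satisfies the Neumann condition and is small in $L^\infty\times W^{1,\infty}$, then this space contains a pair $Z_1$ with $\|Z_1\|\lesssim\|Z_0\|$ such that the solution issued from $(u_0,v_0)+Z_0+Z_1$ has the same blowup time and points, and satisfies \eqref{asymp}.
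\item[(iii)] If every $l_i$ is even, then $(u,v)$ extends to a weak solution on $[0,2T]$, with $u\in C([0,2T];L^p)$ and constant mass. The extension is smooth and positive except at the $N$ space-time points $(x_i,T)$, and \eqref{asymp} also holds for $T<t\le2T$.
\end{enumerate}
\end{theorem}

\begin{remark}[The classical model and low dimensions]
For $k=1$, condition \eqref{JL} reads $d\ge11$, and $\kappa=\gamma\in(2,3]$. Every $l_i\ge2$ is then allowed. The density grows like $(T-t)^{-2l_i/\gamma}$, and the final profile is asymptotic to $2(d-2)r^{-2}$. The data are dense among positive data in $L^p\times W^{1,q}$ for all $p<d/2$, $q<d$. For $\tau=\alpha=1$, density fails at $(p,q)=(d/2,d)$ by the small-data theorem of Cao \cite{Cao}. In dimension three, Theorem~\ref{main} applies when $k>12+8\sqrt2$.
\end{remark}

\subsection{Notations}
The roots of $x(d-2-x)=A$ are $\gamma$ and $\Gamma=d-2-\gamma$. Since $\theta(d-2-\theta)<A$,
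\begin{equation}\label{order}
0<\theta<\gamma<\frac{d-2}2<\Gamma,\qquad\kappa>2 .
\end{equation}
We put $G=H^{-1}$. Then $G'=G^k$, the function $G$ is convex, and
\begin{equation}\label{Hscale}
H(Us)=H(U)+U^{1-k}H(s),\qquad G(H(U)+z)=U\,G(U^{k-1}z).
\end{equation}
Pairs consisting of a density and a signal are denoted by $Z$. In particular, $Z_\lam=(Q_\lam,V_\lam)$ and $Z_*=(U_*,V_*)$. For $Z=(n,\psi)$ and a length $\rho>0$, set
\[
[Z]_\rho=\rho^2|n|+|\psi|+\rho|\nabla\psi| .
\]
We fix a smooth function $0\le\chi\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. From Section~\ref{sec:profile} on, time is translated so that blowup occurs at $t=0$. Positive times are considered only when all $l_i$ are even.

\subsection{Strategy of the proof}
\noindent\textbf{Step 1: The approximate profile.}
For $r\gg\lam$, the leading term of $V_\lam-V_*$ is $-a\lam^\kappa r^{-\gamma}$. If $\lam^\kappa$ is a polynomial in $t$, this term can be completed to a polynomial solution of the linearization at $Z_*$. The choice $\lam^\kappa=c^\kappa(-t)^l$ gives the quantized rates. We join this polynomial to $Z_\lam$ and obtain an error that gains a small power of $r+\sqrt{|t|}$.
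\\[3pt]
\textbf{Step 2: Liouville theorems.}
The linearized system has two local energy identities, one for the free energy and one for its dissipation. Hardy's inequality makes them coercive. Using them alternately, we show that ancient solutions of polynomial growth are polynomial in time. This holds for all $\tau>0$ and takes the place of a spectral analysis in self-similar variables.
\\[3pt]
\textbf{Step 3: Weighted linear estimates.}
Near the core, the remainder is measured with the weight $(r+\lam)^{-\beta}$, where $\gamma<\beta<(d-2)/2$. No nonzero stationary mode of $(Q,V)$ decays this fast, so no modulation is needed. The remaining obstructions form a finite-dimensional space of polynomial solutions, which we remove by adjusting the initial data. The density error is kept in divergence form. This rules out point sources of mass in the limiting problems, which the weight alone does not exclude in low dimensions.
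\\[3pt]
\textbf{Step 4: The nonlinear problem.}
A contraction argument gives solutions up to any time $t_1<0$ close to $0$, with bounds independent of $t_1$. We then let $t_1\to0$. For even $l$ the polynomial $(-t)^l$ is positive for $t>0$, and the same estimates produce the continuation.

\begin{remark}[The endpoint]
We do not treat equality in \eqref{JL}, which includes $k=1$, $d=10$. There $\gamma=(d-2)/2$, and no admissible $\beta$ exists. We also do not claim that the rates above are the only possible ones.
\end{remark}

\section{Construction of the approximate profile}\label{sec:profile}

\subsection{Stationary states}
The next two lemmas are proved in Appendix~\ref{app}. The first is of classical type; see \cite{JL,GNW}.

\begin{lemma}[The regular state]\label{lemQ}
The solution of \eqref{Q} is global and decreasing, and has the following properties.
\begin{enumerate}
\item[(i)] $Q(y)\simeq(1+y)^{-\theta}$ and $y^2Q^k(y)<A$.
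\item[(ii)] The function $\Lambda=-\partial_\lam V_\lam|_{\lam=1}$ satisfies $\Delta\Lambda+Q^k\Lambda=0$ and $\Lambda\simeq(1+y)^{-\gamma}$.
\item[(iii)] There are $a>0$ and $0<\delta<\min\{1,\theta\}$ such that, for $y\ge1$ and $j\ge0$,
\[
\bigl|\partial_y^j(V-V_*+ay^{-\gamma})\bigr|+y^2\bigl|\partial_y^j(Q-U_*+aAy^{-\gamma-2})\bigr|\lesssim_jy^{-\gamma-\delta-j}.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}[The singular state with degradation]\label{lemS}
For small $r>0$ there is a smooth radial pair $\tilde Z=(\tilde U,\tilde V)$ with $\tilde V=H(\tilde U)$, $\Delta\tilde V-\alpha\tilde V+\tilde U=0$, and
\[
|\partial_r^j(\tilde V-V_*)|+r^2|\partial_r^j(\tilde U-U_*)|\lesssim r^{2-\theta+\delta-j},\qquad j=0,1,2 .
\]
\end{lemma}

\subsection{The generalized kernel}
For radial pairs define
\[
\Si(u,v)=(\partial_ru-u^k\partial_rv,\ \Delta v+u),\qquad
\Ki(u,v)=\Bigl(r^{1-d}\int_0^ru\,s^{d-1}ds,\ \tau v\Bigr).
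\]
The error of a radial pair $Z=(u,v)$, with the first equation of \eqref{KS} integrated once, is
\begin{equation}\label{Psi}
\Psi(Z)=\Si(Z)-(0,\alpha v)-\Ki\partial_tZ .
\end{equation}
With $W_*=Ar^{-2}$, the linearization $\Li=\Si'(Z_*)$ is
\[
\Li(n,\psi)=(W_*\partial_r\mu,\ \Delta\psi+n),\qquad\mu=n/W_*-\psi .
\]

\begin{lemma}[Generalized kernel]\label{lemT}
There are radial pairs $T_j=(n_j,\psi_j)$, $j\ge0$, such that
\[
T_0=(Ar^{-\gamma-2},r^{-\gamma}),\qquad\Li T_0=0,\qquad\Li T_{j+1}=\Ki T_j,
\]
and $r^2n_j,\ \psi_j\in r^{2j-\gamma}\R[\log r]$.
\end{lemma}

\begin{proof}
The identity $\Li T_0=0$ follows from $\gamma(d-2-\gamma)=A$. Given $T_j$, the integral in $\Ki T_j$ converges because $\gamma+2<d$. We solve successively
\[
W_*\partial_r\mu_{j+1}=r^{1-d}\int_0^rn_js^{d-1}ds,\qquad(\Delta+W_*)\psi_{j+1}=\tau\psi_j-W_*\mu_{j+1},
\]
and put $n_{j+1}=W_*(\mu_{j+1}+\psi_{j+1})$. Both equations can be solved in $r^{2j+2-\gamma}\R[\log r]$, since any nonzero polynomial in $r\partial_r$ maps this space onto itself.
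\end{proof}

\subsection{The profile near one point}
Fix an integer $l>\kappa/2$ and $c>0$. Set
\begin{equation}\label{scales}
\lam=c|t|^{l/\kappa},\qquad\rho=r+\lam,\qquad R=r+\sqrt{|t|},\qquad\E=R^{2l}\rho^{-\kappa}.
\end{equation}
For small $R$ we have
\begin{equation}\label{rhoR}
R^{2l/\kappa}\lesssim\rho\le R,\qquad\E\lesssim1 .
\end{equation}
At the times under consideration, $\lam^\kappa$ equals the polynomial $b(t)=c^\kappa(-t)^l$. Define
\[
\Theta=-a\sum_{j=0}^lb^{(j)}(t)T_j,\qquad\Theta^\flat=\Theta+a\lam^\kappa T_0 .
\]
Lemma~\ref{lemT} gives $\Li\Theta=\Ki\partial_t\Theta$. The local profile is
\begin{equation}\label{Zloc}
Z^{\loc}=(u^{\loc},v^{\loc})=Z_\lam+\bigl(1-\chi(r/\lam)\bigr)\bigl(\tilde Z-Z_*+\Theta^\flat\bigr).
\end{equation}
It is smooth for $t\ne0$. We measure radial perturbations and errors by the scale-invariant pointwise quantities
\begin{gather*}
\langle(n,\psi)\rangle=\rho^\theta(|n|+\rho|\partial_rn|)+\rho^{\theta-2}(|\psi|+\rho|\partial_r\psi|+\rho^2|\partial_r^2\psi|),\\
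|(F,g)|_*=\rho^{\theta+1}|F|+\rho^\theta|g| .
\end{gather*}

\begin{proposition}[Approximate profile]\label{proploc}
There is $\delta_0>0$ such that, for $R$ small,
\begin{equation}\label{locest}
\langle Z^{\loc}-Z_\lam\rangle\lesssim R^{\delta_0},\qquad|\Psi(Z^{\loc})|_*\lesssim\E R^{\delta_0},\qquad|\partial_tu^{\loc}|\lesssim r^{-\gamma-2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\eps=(\lam/\sqrt{|t|})^{1/2}$. This is a constant times a positive power of $|t|$, so it is bounded by a positive power of $R$. We split at the radius $\lam/\eps=\eps\sqrt{|t|}$. The letter $\ell$ denotes a sufficiently large fixed power of $|\log R|$.

\step{1} Bounds for the pieces.
Put $\Xi=Z_\lam-Z_*+a\lam^\kappa T_0$. By \eqref{Hscale}, $\Xi$ is the rescaling by $\lam$ of the pair estimated in Lemma~\ref{lemQ}(iii). For $r\ge\lam$, Lemmas~\ref{lemQ}--\ref{lemT} and \eqref{rhoR} give
\begin{equation}\label{pieces}
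\begin{gathered}
\langle Z_\lam-Z_*\rangle\lesssim(\lam/r)^\kappa,\qquad\langle\Xi\rangle+|t|\langle\partial_t\Xi\rangle\lesssim(\lam/r)^{\kappa+\delta},\qquad\langle\tilde Z-Z_*\rangle\lesssim r^\delta,\\
\langle\Theta\rangle\lesssim\E\ell,\qquad\langle\Theta^\flat\rangle+R^2\langle\partial_t\Theta^\flat\rangle\lesssim\E\ell\,r^2/R^2 .
\end{gathered}
\end{equation}
In this region, at any pair with $u\simeq\rho^{-\theta}$ and $|\partial_rv|\lesssim\rho^{1-\theta}$, the first and second derivatives of $\Si$ are pointwise bounded from $\langle\cdot\rangle$ to $|\cdot|_*$. This follows from $k\theta=2$.

\step{2} The region $r\le\lam/\eps$.
Here $R\simeq\sqrt{|t|}$, $\rho\lesssim\eps R$ and $\E\simeq(\lam/\rho)^\kappa$. By \eqref{pieces},
\[
\langle Z^{\loc}-Z_\lam\rangle\lesssim r^\delta+\eps^2\ell .
\]
Since $-\partial_\lam Z_\lam|_{\lam=1}=(Q^k\Lambda,\Lambda)$, Lemma~\ref{lemQ}(ii) and \eqref{pieces} yield
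\begin{equation}\label{dtinner}
\rho^2|\partial_tu^{\loc}|+|\partial_tv^{\loc}|\lesssim|t|^{-1}\E\rho^{2-\theta}\simeq|t|^{l-1}\rho^{-\gamma}.
\end{equation}
The time derivative of the cutoff is included here, because it is supported where $\E\simeq1$. As $\gamma+2<d$, integration gives
\[
|\Ki\partial_tZ^{\loc}|_*\lesssim\E\rho^2/|t|\lesssim\E\eps^2 .
\]

We turn to $\Si(Z^{\loc})-(0,\alpha v^{\loc})$. For $r\le2\lam$ we use $\Si(Z_\lam)=0$, $\E\simeq1$ and
\[
\rho^\theta|v^{\loc}|\lesssim\lam^\theta|\log\lam|+\lam^2\lesssim\lam^\delta .
\]
These give the bound $\E(\lam^\delta+\eps^2\ell)$.

For $r\ge2\lam$, we remove $\Theta^\flat$ at a cost $O(\E\eps^2\ell)$. What remains is $Z_*+(Z_\lam-Z_*)+(\tilde Z-Z_*)$. The first component of $\Si$ vanishes at $Z_*$, $Z_\lam$ and $\tilde Z$. Its value at this sum is therefore a mixed second difference, of size
\[
O\bigl(\langle Z_\lam-Z_*\rangle\langle\tilde Z-Z_*\rangle\bigr)=O(\E r^\delta).
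\]
The second component, including $-\alpha v$, equals $-\alpha(V_\lam-V_*)$ and has size $O(\E r^2)$.

\step{3} The region $r\ge\lam/\eps$.
Now $Z^{\loc}=\tilde Z+\Theta+\Xi$. If $r\le\sqrt{|t|}$, then $\E\lesssim\eps^\kappa$. Otherwise $\E\simeq R^{2l-\kappa}$. In both cases $\E$ is bounded by a positive power of $R$, and so is
\[
\langle Z^{\loc}-Z_\lam\rangle\lesssim r^\delta+\E\ell .
\]
Expanding at the stationary pair $\tilde Z$, we obtain
\[
\bigl|\Si(Z^{\loc})-(0,\alpha v^{\loc})-\Li\Theta\bigr|_*\lesssim r^\delta\langle\Theta\rangle+\langle\Theta\rangle^2+\langle\Xi\rangle\lesssim\E\bigl(r^\delta\ell+\E\ell^2+\eps^\delta\bigr).
\]
Since $\Li\Theta=\Ki\partial_t\Theta$, it remains to estimate $\Ki(\dot n,\dot\psi)$, where $(\dot n,\dot\psi)=\partial_t(Z^{\loc}-\Theta)$. At every radius $0<s\le r$,
\[
s^2|\dot n(s)|+|\dot\psi(s)|\lesssim|t|^{l-1}s^{-\gamma}(\lam/s)^\delta .
\]
For $s\ge2\lam$ this is the bound on $\partial_t\Xi$. For $s\le2\lam$ it follows from \eqref{dtinner} and the formula for $\Theta$. Since $\gamma+2+\delta<d$, we conclude that
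\[
|\Ki(\dot n,\dot\psi)|_*\lesssim|t|^{l-1}r^{2-\kappa}(\lam/r)^\delta\lesssim\E\eps^\delta .
\]

This proves the first two bounds in \eqref{locest}. The third follows from \eqref{dtinner} in the first region, and from $\partial_tZ^{\loc}=\partial_t\Theta+\partial_t\Xi$ in the second.
\end{proof}

\subsection{Localization}
Let $r_i=|x-x_i|$, and let $Z_i^{\loc}$ be the profile centered at $x_i$ with parameters $l_i,c_i$. We take $\delta_0$ to be the smallest of the corresponding exponents. Fix $\eta\in C_c^\infty(\Omega\setminus\{x_1,\dots,x_N\})$ with $\int\eta=1$. Let $r_0$ be so small that the closed balls $\overline B(x_i,2r_0)$ are disjoint and lie in $\Omega\setminus\operatorname{supp}\eta$. Define
\begin{equation}\label{Zsharp}
Z^\sharp=(u^\sharp,v^\sharp)=(\bar u,\bar v)+\sum_i\chi(r_i/r_0)\bigl(Z_i^{\loc}-(\bar u,\bar v)\bigr)+(m(t)\eta,0),
\end{equation}
where $m(t)$ is determined by $\int u^\sharp=\int\bar u$.

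For $|t|\le r_0^2$, \eqref{locest} gives $|m|\lesssim r_0^{d-\theta}$ and $|m'|\lesssim1$. On $B(x_i,2r_0)$ it also gives, with constants independent of $r_0$,
\[
|u^\sharp-\bar u|\lesssim r_i^{-\theta},\qquad|v^\sharp-\bar v|+r_i|\nabla(v^\sharp-\bar v)|\lesssim r_i^{2-\theta}+|\log r_i| .
\]
Moreover, $V_\lam\gtrsim1+\rho^{2-\theta}$ when $\rho$ is small. We may therefore fix $r_0$ so that $u^\sharp$ and $v^\sharp$ are bounded below by a positive constant and
\begin{equation}\label{close2}
\|u^\sharp(t)-\bar u\|_{L^p}+\|v^\sharp(t)-\bar v\|_{W^{1,q}}<\varepsilon/2 .
\end{equation}
From now on constants may depend on $r_0$.

In $B_i=B(x_i,r_0)$ we define $\rho,R,\E$ by \eqref{scales}, using $r_i,l_i,c_i$. Outside these balls we set all three equal to $1$. Then, throughout $\Omega$,
\begin{equation}\label{size}
u^\sharp\simeq\rho^{-\theta},\qquad|\nabla v^\sharp|\lesssim\rho^{1-\theta},\qquad v^\sharp\gtrsim\rho^{2-\theta}.
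\end{equation}

\begin{proposition}[Error in divergence form]\label{propglob}
For small $t\ne0$ there are a vector field $F^\sharp$ and a function $g^\sharp$ with $|(F^\sharp,g^\sharp)|_*\lesssim\E R^{\delta_0}$ such that
\[
\partial_tu^\sharp=\nabla\cdot\bigl(\nabla u^\sharp-(u^\sharp)^k\nabla v^\sharp-F^\sharp\bigr),\qquad\tau\partial_tv^\sharp=\Delta v^\sharp-\alpha v^\sharp+u^\sharp-g^\sharp .
\]
The first equation holds weakly, with zero flux through $\partial\Omega$.
\end{proposition}

\begin{proof}
Write $\Psi(Z_i^{\loc})=(F_i,g_i)$. The second equation defines $g^\sharp$. It equals $g_i$ in $B_i$ and is bounded elsewhere.

Set
\[
F^0=\sum_i\chi(2r_i/r_0)F_i\nabla r_i,\qquad f=\nabla\cdot\bigl(\nabla u^\sharp-(u^\sharp)^k\nabla v^\sharp-F^0\bigr)-\partial_tu^\sharp .
\]
The function $f$ vanishes on each $B(x_i,r_0/2)$, is bounded uniformly in $t$, and has mean zero. On the connected domain $\Omega'=\Omega\setminus\bigcup_i\overline B(x_i,r_0/2)$, solve $\Delta h=f$ with $\partial_\nu h=0$ on $\partial\Omega'$. Elliptic estimates give $|\nabla h|\lesssim1$. We take $F^\sharp=F^0+\mathbf 1_{\Omega'}\nabla h$.
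\end{proof}

\section{Liouville theorems}\label{sec:liouville}
In this section we study the limits of the linearized problem under rescaling. They have the form
\begin{equation}\label{model}
\partial_tn=\nabla\cdot(W\nabla\mu),\qquad\tau\partial_t\psi=\Delta\psi+n,\qquad\mu=n/W-\psi .
\end{equation}
In the \emph{regular case}, $W=Q^k$ on $\R^d$, and we put $\varrho=1+r$. In the \emph{singular case}, $W=W_*$ on $\R^d\setminus\{0\}$, and we put $\varrho=r$. In both cases $W\simeq\varrho^{-2}$ and $W\le Ar^{-2}$.

The principal part of \eqref{model} is triangular. Applying scalar interior estimates alternately to the two equations shows that weak solutions with $n,\psi,\nabla\psi$ locally bounded are smooth. It also gives the usual scaled bounds for all derivatives on backward parabolic cylinders of radius comparable to $\varrho$.

\begin{definition}[Conservative solutions]
In the singular case, a solution $Z=(n,\psi)$ is \emph{conservative} if $n$ is locally integrable across $x=0$ and
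\begin{equation}\label{cons}
\frac d{dt}\int n\xi=-\int W\nabla\mu\cdot\nabla\xi
\end{equation}
in the sense of distributions, for each $\xi\in C_c^\infty(\R^d)$ that is constant near $0$. All solutions in the singular case are assumed to be conservative.
\end{definition}

\subsection{Polynomial dependence on time}

\begin{lemma}[Ancient solutions are polynomial]\label{lempoly}
Let $0<\beta<(d-2)/2$ and $M\ge0$. Suppose that $Z$ solves \eqref{model} for $t<t_1$ and
\[
[Z]_\varrho\lesssim\varrho^{-\beta}\bigl(1+r+\sqrt{|t|}\bigr)^M .
\]
Then $\partial_t^mZ=0$ whenever $4m>d+2M$.
\end{lemma}

\begin{proof}
We may take $t_1=0$. The hypotheses are preserved by convolution in time with a smooth kernel supported in $(0,1)$, and by projection onto a spherical harmonic. It suffices to treat the resulting solutions. Thus we assume that every $\partial_t^mZ$ satisfies the stated bound for $t\le0$, and that $Z$ lies in a single spherical mode, with eigenvalue $\omega\ge0$.

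\step{1} Behavior at the origin.
In the singular case we claim that $W|\nabla\mu|^2$ is integrable near $0$ and that
\begin{equation}\label{flux0}
r^{d-3}|\partial_t^j\mu|\,|\nabla\partial_t^m\mu|\to0\quad\text{as }r\to0,
\end{equation}
locally uniformly in $t$, for all $j,m$. The estimates below apply equally to all time derivatives.

If $\omega=0$, then \eqref{cons} gives $Ar^{d-3}\partial_r\mu=\int_0^r\partial_tn\,s^{d-1}ds$. Hence $\partial_r\mu=O(r^{1-\beta})$. Since $\mu=O(r^{-\beta})$ and $2\beta<d-2$, the claim follows.

If $\omega>0$, the radial coefficient of $\mu$ satisfies
\[
\partial_r^2\mu+\frac{d-3}r\partial_r\mu-\frac\omega{r^2}\mu=\frac{r^2}A\partial_tn=O(r^{-\beta}).
\]
Let $e_-<(4-d)/2<e_+$ be the roots of $e(e+d-4)=\omega$. We have $e_-<-\beta$, because
\[
\beta(\beta+4-d)\le\tfrac32\beta<d-1\le\omega .
\]
Choose $e$ with $(4-d)/2<e<\min\{e_+,2-\beta\}$. Variation of constants gives $\mu=Cr^{e_-}+O(r^e)$, with the corresponding formula for $\partial_r\mu$. The bound $\mu=O(r^{-\beta})$ forces $C=0$. Thus $|\mu|+r|\nabla\mu|\lesssim r^e$, and the claim follows from $2e+d-4>0$.

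\step{2} Two energy identities.
Define
\[
\mathsf e(Z)=|\nabla\psi|^2-W\psi^2+W\mu^2=|\nabla\psi|^2-2n\psi+\frac{n^2}W,\qquad
\mathsf d(Z)=W|\nabla\mu|^2+\tau\psi_t^2 .
\]
Direct differentiation, using \eqref{model}, gives
\begin{align}
\partial_t\mathsf e(Z)+2\mathsf d(Z)&=2\nabla\cdot(W\mu\nabla\mu+\psi_t\nabla\psi),\label{id1}\\
\partial_t\mathsf d(Z)+2\mathsf e(Z_t)&=2\nabla\cdot(W\mu_t\nabla\mu+\psi_t\nabla\psi_t).\label{id2}
\end{align}
For $L\ge1$ and $-L^2\le t\le0$, put
\[
E_m=\int_{r<L}\mathsf e(\partial_t^mZ),\qquad D_m=\int_{r<L}\mathsf d(\partial_t^mZ),\qquad K_m=L^{d-2+2M-4m}.
\]
On $r=L$, interior estimates give $|\nabla^j\partial_t^m(\psi,\mu)|\lesssim L^{M-j-2m}$.

We apply \eqref{id1} and \eqref{id2} to $\partial_t^mZ$ and integrate over $r<L$. The origin contributes nothing: the fluxes involving $\mu$ vanish by \eqref{flux0}, and those involving $\psi$ are $O(r^{d-2-2\beta})$. Therefore
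\begin{equation}\label{odes}
E_m'+2D_m=O(L^{-2}K_m),\qquad D_m'+2E_{m+1}=O(K_{m+1}).
\end{equation}
Hardy's inequality on a ball reads
\[
\frac{(d-2)^2}4\int_{r<L}\frac{\psi^2}{r^2}\le\int_{r<L}|\nabla\psi|^2+\frac{d-2}{2L}\int_{r=L}\psi^2 .
\]
Since $A<(d-2)^2/4$, there are constants $C_m$, independent of $L$, such that
\begin{equation}\label{coercive}
\tilde E_m:=E_m+C_mK_m\gtrsim\int_{r<L}W\bigl(|\partial_t^m\psi|^2+|\partial_t^m\mu|^2\bigr)\ge0 .
\end{equation}

\step{3} Iteration.
Let $I_j=(-2^{-j}L^2,0)$. We show by induction that
\begin{equation}\label{iter}
\int_{I_{2m}}\tilde E_m\,dt\lesssim L^2K_m=L^{d+2M-4m}.
\end{equation}
For $m=0$ this follows from the assumed bound, since $2\beta+2<d$.

Assume \eqref{iter}. Multiply the first relation in \eqref{odes} by a nondecreasing cutoff that vanishes at the left end of $I_{2m}$, equals $1$ on $I_{2m+1}$, and has derivative $O(L^{-2})$. Since $\tilde E_m(0)\ge0$, integration gives $\int_{I_{2m+1}}D_m\lesssim K_m$. The same argument for the second relation, using $D_m(0)\ge0$, gives
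\[
\int_{I_{2m+2}}\tilde E_{m+1}\lesssim L^{-2}K_m=L^2K_{m+1}.
\]
This proves \eqref{iter}. If $4m>d+2M$, we let $L\to\infty$ and conclude from \eqref{coercive}.
\end{proof}

\subsection{Classification}
Let $\omega$ run over the eigenvalues of $-\Delta_{\mathbb S^{d-1}}$. The \emph{indicial roots} of the mode $\omega$ are the solutions $e$ of
\begin{equation}\label{roots}
e(e+d-4)=\omega\qquad\text{or}\qquad e(e+d-2)=\omega-A .
\end{equation}
They are real, and their absolute values tend to infinity with $\omega$. Let $\Sigma$ be the countable set of numbers $e+2j$, where $e$ is an indicial root and $j\ge0$ is an integer.

Assume that
\begin{equation}\label{generic}
\gamma<\beta<\frac{d-2}2,\qquad\sigma>-\beta,\qquad-\beta\notin\Sigma,\qquad\sigma\notin\Sigma .
\end{equation}
Let $\Pol_\sigma$ be the space of solutions in the singular case that are polynomial in $t$ and satisfy
\begin{equation}\label{growth}
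[Z]_r\lesssim r^{-\beta}\bigl(1+r+\sqrt{|t|}\bigr)^{\sigma+\beta}
\end{equation}
for $t\le0$. This space is invariant under $(n,\psi)\mapsto(L^2n,\psi)(Lx,L^2t)$.

\begin{proposition}[Liouville theorems]\label{liouville}
Under \eqref{generic}, the following hold for ancient solutions of \eqref{model}.
\begin{enumerate}
\item[(i)] In either case, $[Z]_\varrho\lesssim\varrho^{-\beta}$ implies $Z=0$.
\item[(ii)] In the singular case, a solution satisfying \eqref{growth} for $t<t_1\le0$ is the restriction of an element of $\Pol_\sigma$. This space is finite-dimensional. An element that vanishes on an annulus at one time is zero.
\item[(iii)] In the singular case, if $[Z]_r\lesssim r^{-\beta}(r+\sqrt{|t|})^{\sigma+\beta}$ for all $t<0$, then $Z=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In all three parts, $Z$ is polynomial in $t$ by Lemma~\ref{lempoly}. In (i) it is bounded in $t$, and hence stationary.

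Consider (i) in the regular case. We have $\nabla\cdot(W\nabla\mu)=0$ and $\mu\to0$ at infinity, so $\mu=0$ by the maximum principle. Then $\Delta\psi+W\psi=0$. By Lemma~\ref{lemQ}(ii), this means $\nabla\cdot(\Lambda^2\nabla(\psi/\Lambda))=0$. Since $\beta>\gamma$, the quotient $\psi/\Lambda$ tends to zero at infinity, and so it vanishes.

In the singular case, the mode $\omega$ satisfies
\begin{align*}
\Bigl(\partial_r^2+\frac{d-3}r\partial_r-\frac\omega{r^2}\Bigr)\mu&=\partial_t(\mu+\psi),\\
\Bigl(\partial_r^2+\frac{d-1}r\partial_r+\frac{A-\omega}{r^2}\Bigr)\psi&=\tau\partial_t\psi-\frac A{r^2}\mu .
\end{align*}
We solve these Euler equations in descending powers of $t$, first for $\mu$ and then for $\psi$. The solutions of bounded degree in $t$ form a finite-dimensional space. For each of them, $\mu$ and $\psi$ are finite sums of terms $t^jr^e(\log r)^h$ with $e\in\Sigma$. Only the indicial roots of the mode occur in the top coefficient in $t$. In (i), the bound permits only $e=-\beta$, which is excluded. This completes the proof of (i).

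Under \eqref{growth}, the degree in $t$ is at most $(\sigma+\beta)/2$. Each coefficient is a linear combination of values of $Z$ at finitely many times. Its $\mu$ and $\psi$ are therefore $O(r^{-\beta}(1+r)^{\sigma+\beta})$, and \eqref{growth} extends up to $t=0$. It follows that a mode can be present only if it has an indicial root in $[-\beta,\sigma]$. There are finitely many such modes, so $\dim\Pol_\sigma<\infty$.

The elements of $\Pol_\sigma$ are real analytic in $x\ne0$. If one vanishes on an annulus at some time, it vanishes for all $x$ at that time. By \eqref{model}, so do all its time derivatives. This proves (ii).

For (iii), fix $x\ne0$ and $t<0$. By (ii), $(L^2n,\psi)(Lx,L^2t)$ is a finite sum of multiples of $L^e(\log L)^h$ with $e\in\Sigma$. It is $O(L^\sigma)$ both as $L\to0$ and as $L\to\infty$. Since $\sigma\notin\Sigma$, it vanishes.
\end{proof}

\section{Weighted linear estimates}\label{sec:linear}

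\subsection{Setup of the equation}
The linearization of \eqref{KS} at $Z^\sharp$, with sources $F$ and $g$, is
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\partial_tn=\nabla\cdot(\nabla n+J),\qquad J=F-k(u^\sharp)^{k-1}n\nabla v^\sharp-(u^\sharp)^k\nabla\psi,\\
&\tau\partial_t\psi=\Delta\psi-\alpha\psi+n+g,
\end{aligned}\right.
\end{equation}
with zero boundary fluxes. We consider it on two kinds of intervals $[t_0,t_1]$:
\[
\text{\emph{before blowup}: }\ t_0=-T,\ -T^2\le t_1<0;\qquad\text{\emph{after blowup}: }\ 0<t_0<t_1=T .
\]
For bounded $t>0$, the Neumann heat semigroup satisfies the standard estimates
\begin{equation}\label{heat}
\|e^{t\Delta}\nabla\cdot f\|_\infty\lesssim t^{-1/2}\|f\|_\infty,\qquad\|\nabla e^{t\Delta}f\|_\infty\lesssim\min\bigl\{t^{-1/2}\|f\|_\infty,\|\nabla f\|_\infty\bigr\}.
\end{equation}
They follow from the Gaussian bounds for its kernel and the gradient of its kernel. The coefficients of \eqref{lin} are bounded on $[t_0,t_1]$. Hence, for bounded sources and initial values in $L^\infty\times W^{1,\infty}$, Duhamel's formula gives a unique solution bounded in that space. Our task is to estimate it uniformly in the interval.

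Choose $\delta_2\in(\delta_0/4,\delta_0/2)$, and then a small $\delta_1>0$, so that
\[
\beta=\gamma+\delta_1,\qquad\sigma_i=2l_i-\gamma+\delta_2
\]
satisfy \eqref{generic} and $\delta_1(2l_i/\kappa-1)\le\delta_2/2$ for every $i$. Put $\delta_*=\delta_2/2$, and define
\[
w=\rho^{-\beta}R^{\sigma_i+\beta}\quad\text{in }B_i,\qquad w=1\quad\text{elsewhere}.
\]
Then $\rho^{\theta-2}w=\E R^{\delta_2}(R/\rho)^{\delta_1}$, and \eqref{rhoR} gives
\begin{equation}\label{wbounds}
\E R^{\delta_0/2}\lesssim\rho^{\theta-2}w\lesssim R^{\delta_*}.
\end{equation}
With suprema over $\Omega\times[t_0,t_1]$, set
\[
\|Z\|_X=\sup\frac{[Z]_\rho}w,\qquad\|(F,g)\|_Y=\sup\frac{\rho^3|F|+\rho^2|g|}{w\,(1+\rho/\sqrt T)} .
\]
For an initial value, $\|Z_0\|_X$ denotes the same supremum at $t=t_0$.

Proposition~\ref{propglob} and \eqref{wbounds} imply
\begin{equation}\label{small}
\|(F^\sharp,g^\sharp)\|_Y\lesssim e_T:=\sup_{x\in\Omega,\ 0<|t|\le T}\frac{R^{\delta_0/2}}{1+\rho/\sqrt T}\longrightarrow0\qquad\text{as }T\to0 .
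\end{equation}
To see the limit, separate the regions $\rho\le T^{1/4}$ and $\rho\ge T^{1/4}$.

Before blowup we also use finitely many initial parameters. For $P=(P_i)\in\Pol:=\bigoplus_i\Pol_{\sigma_i}$, with $P_i=(n_{P_i},\psi_{P_i})$, define
\[
\Ii P=\sum_i\chi\Bigl(\frac{2r_i}{r_0}\Bigr)\Bigl(1-\chi\Bigl(\frac{r_i}{\lam_i(-T)}\Bigr)\Bigr)T^{\sigma_i/2}\bigl(T^{-1}n_{P_i},\psi_{P_i}\bigr)\Bigl(\frac{x-x_i}{\sqrt T},-1\Bigr)-(m_P\eta,0).
\]
Here $m_P$ is chosen so that the first component has mean zero. Fix a norm $|\cdot|$ on $\Pol$. By \eqref{growth} and the integrability of $w\rho^{-2}\lesssim\rho^{-\theta}$,
\begin{equation}\label{IP}
\|\Ii P\|_X\lesssim|P|
\end{equation}
uniformly in $T$. We match these parameters with the same number of conditions at the final time:
\begin{equation}\label{final}
\int_{1<|y|<2}\bigl(|t_1|n,\psi\bigr)\bigl(x_i+\sqrt{|t_1|}\,y,t_1\bigr)\cdot P'(y,-1)\,dy=0\qquad\text{for all }P'\in\Pol_{\sigma_i},\ 1\le i\le N .
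\end{equation}

\subsection{Control away from the parabolic region}

\begin{lemma}[Outer estimate]\label{far}
There is a constant $C$ such that, for every $K\ge2$ and all sufficiently small $T$, solutions of \eqref{lin} satisfy
\[
\frac{[Z]_\rho}w\le C\Bigl(\|Z(t_0)\|_X+\|(F,g)\|_Y+\frac1K\|Z\|_X\Bigr)\qquad\text{where }\min_ir_i\ge K\sqrt T .
\]
\end{lemma}

\begin{proof}
For a spatial cutoff $\xi$ that is constant near $\partial\Omega$,
\begin{equation}\label{cut}
\begin{aligned}
(\partial_t-\Delta)(\xi n)&=\nabla\cdot(\xi J-2n\nabla\xi)+n\Delta\xi-J\cdot\nabla\xi,\\
(\tau\partial_t-\Delta)(\xi\psi)&=\xi(n-\alpha\psi+g)-2\nabla\xi\cdot\nabla\psi-\psi\Delta\xi .
\end{aligned}
\end{equation}
For $K\sqrt T\le s\le r_0/4$, take $\xi=1$ on $\{s\le r_i\le2s\}$, supported in $\{s/2\le r_i\le4s\}$, with $|\nabla^j\xi|\lesssim s^{-j}$. On its support, $\rho\simeq s$ and $w\simeq s^{\sigma_i}$ throughout $[t_0,t_1]$. By \eqref{size},
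\[
s^3|J|+s^2|g|\lesssim s^{\sigma_i}\Bigl(\|Z\|_X+\frac s{\sqrt T}\|(F,g)\|_Y\Bigr).
\]
The time interval has length at most $T$. Duhamel's formula and \eqref{heat} therefore give
\[
[\xi Z]_s\lesssim s^{\sigma_i}\Bigl(\|Z(t_0)\|_X+\frac{\sqrt T}s\|Z\|_X+\|(F,g)\|_Y\Bigr).
\]
For the remaining region, use $s=1$ and a fixed cutoff that equals $1$ where $\min_ir_i\ge r_0/2$ and vanishes near the points $x_i$.
\end{proof}

\subsection{The uniform estimate}

\begin{proposition}[Linear solvability]\label{linear}
There is a constant $C$ such that the following hold for all sufficiently small $T$, uniformly in $t_0$ and $t_1$.
\begin{enumerate}
\item[(i)] Before blowup, given $(Z_0,F,g)$, there is a unique $P\in\Pol$ for which the solution of \eqref{lin} with $Z(-T)=Z_0+\Ii P$ satisfies \eqref{final}. It depends linearly on the data, and
\[
\|Z\|_X+|P|\le C\bigl(\|Z_0\|_X+\|(F,g)\|_Y\bigr).
\]
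\item[(ii)] After blowup, the solution with $Z(t_0)=Z_0$ satisfies the same estimate, with $P=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
It is enough to prove the a priori estimates. Indeed, \eqref{final} is a square linear system for $P$, and the estimate shows that its kernel is trivial.

Suppose that an estimate fails. Then there are $T_j\to0$, intervals $[t_{0,j},t_{1,j}]$ and solutions with
\begin{equation}\label{normal}
\|Z_j\|_X+|P^j|=1,\qquad\|Z_{0,j}\|_X+\|(F_j,g_j)\|_Y\to0 .
\end{equation}
We pass to subsequences without comment.

\step{1} Rescaled limits.
We will consider rescalings
\begin{equation}\label{rescale}
\hat Z_j(y,t)=M_j^{-1}(s_j^2n_j,\psi_j)(x_i+s_jy,\ \bar t_j+s_j^2t),\qquad s_j\lesssim\sqrt{T_j}.
\end{equation}
In each use, the rescaled function $\lam_i/s_j$ tends locally uniformly to $1$ or to $0$. These alternatives correspond to the regular and singular cases of Section~\ref{sec:liouville}. Also, $[\hat Z_j]_\varrho\lesssim\varrho^{-\beta}$ on bounded sets. In the singular case, local convergence is understood away from $y=0$.

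By \eqref{locest} and Lemma~\ref{lemQ}, the rescaled coefficients converge locally uniformly:
\[
s_j^2(u^\sharp)^k\to W,\qquad s_jk(u^\sharp)^{k-1}\nabla v^\sharp\to\nabla W/W,\qquad\alpha s_j^2\to0 .
\]
The rescaled sources tend to zero locally uniformly, since $\rho/\sqrt{T_j}$ is bounded on bounded sets. When the rescaled initial times stay bounded, the rescaled initial values will converge locally in $C^0\times C^1$, either to zero or to a smooth pair.

Apply \eqref{cut} in the rescaled variables, with an additional time cutoff if the initial time tends to $-\infty$. It expresses $\xi\hat Z_j$ as the heat evolution of its initial value plus a Duhamel term. For the Duhamel term, $n$, $\psi$ and $\nabla\psi$ are uniformly H\"older continuous in space and time. Hence $\hat n_j$, $\hat\psi_j$ and $\nabla\hat\psi_j$ converge locally uniformly, up to the initial and final times. The limit is a weak solution of \eqref{model}.

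In the singular case the limit is conservative. To see this, test the first equation of \eqref{lin} with a function that is constant in space near $y=0$. The flux is then evaluated only away from the origin. The terms containing $\hat n_j$, including its initial value, converge by domination, because $|y|^{-2-\beta}$ is locally integrable.

Finally, suppose that the limiting initial time is finite. Then we may join the limit to any ancient solution that has the same value at that time. The result is an ancient weak solution, conservative in the singular case. In particular, a limit with zero initial value may be extended by zero.

\step{2} The initial parameters tend to zero.
This step concerns (i) only. Let $P^j\to P$. For each $i$, use \eqref{rescale} with $s_j=\sqrt{T_j}$, $\bar t_j=0$ and $M_j=T_j^{\sigma_i/2}$. Since $|t_{1,j}|\le T_j^2$, the limit is defined for $-1\le t<0$. Its initial value is $P_i(\cdot,-1)$.

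Extend this limit by $P_i$ for $t<-1$. The resulting solution satisfies the hypothesis of Proposition~\ref{liouville}(iii), so $P_i=0$. By \eqref{IP} and \eqref{normal}, in both (i) and (ii) we now have
\[
\|Z_j\|_X\to1,\qquad\|Z_j(t_{0,j})\|_X\to0 .
\]

\step{3} The three scales.
Fix a large $K$ in Lemma~\ref{far}. There are an index $i$ and points $(z_j,t_j)$ such that
\[
[Z_j]_\rho(z_j,t_j)\ge\tfrac12w(z_j,t_j),\qquad d_j:=|z_j-x_i|\le K\sqrt{T_j}.
\]
Take $M_j=w(z_j,t_j)$. In each case below, Step 1 produces a nonzero ancient solution $Z$, after extension by zero if necessary.

\case{I} $d_j\lesssim\lam_i(t_j)$.
Choose $s_j=\lam_i(t_j)$ and $\bar t_j=t_j$. Since $s_j^2\ll|t_j|$, both $\lam_i/s_j$ and $R/\sqrt{|t_j|}$ tend to $1$ on bounded rescaled sets. The limit belongs to the regular case and satisfies $[Z]_\varrho\lesssim\varrho^{-\beta}$. This contradicts Proposition~\ref{liouville}(i).

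\case{II} $\lam_i(t_j)\ll d_j\ll\sqrt{|t_j|}$.
Choose $s_j=d_j$ and $\bar t_j=t_j$. Now $\lam_i/s_j\to0$ and $R/\sqrt{|t_j|}\to1$. The limit belongs to the singular case and satisfies $[Z]_r\lesssim r^{-\beta}$. This again contradicts Proposition~\ref{liouville}(i).

\case{III} $d_j\gtrsim\sqrt{|t_j|}$.
Choose $s_j=d_j$ and $\bar t_j=0$. Since $s_j\to0$ and $2l_i>\kappa$, the limit belongs to the singular case. It satisfies
\[
[Z]_r\lesssim r^{-\beta}\bigl(r+\sqrt{|t|}\bigr)^{\sigma_i+\beta}.
\]
In (ii), $Z$ vanishes for $t<0$. It is polynomial in $t$ by Lemma~\ref{lempoly}, and hence zero.

In (i), let $t_*=\lim t_{1,j}/s_j^2\in(-\infty,0]$. If $t_*=0$, then $Z=0$ by Proposition~\ref{liouville}(iii). If $t_*<0$, then $Z\in\Pol_{\sigma_i}$, and \eqref{final} passes to the limit. By scale invariance we may choose $P'$ to be the rescaling of $Z$ by $\sqrt{|t_*|}$. This shows that $Z(\cdot,t_*)$ vanishes on an annulus, so $Z=0$ by Proposition~\ref{liouville}(ii).

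\medskip
Every case leads to a contradiction, and the proposition follows.
\end{proof}

\section{Proof of the main theorem}

The pair $(u,v)=Z^\sharp+Z$ solves \eqref{KS} exactly when $Z=(n,\psi)$ solves \eqref{lin} with $g=g^\sharp$ and $F=F^\sharp+\Ni(Z)$, where
\[
\Ni(Z)=-\bigl[(u^\sharp+n)^k-(u^\sharp)^k-k(u^\sharp)^{k-1}n\bigr]\nabla v^\sharp-\bigl[(u^\sharp+n)^k-(u^\sharp)^k\bigr]\nabla\psi .
\]

\begin{proposition}[The nonlinear problem]\label{nonlinear}
There is $\eps_0>0$ such that the following holds for small $T$, on intervals of either kind. Let $Z_0$ be smooth, satisfy the Neumann condition, and have $\|Z_0\|_X\le\eps_0$. Then \eqref{KS} has a positive classical solution $Z^\sharp+Z$ on $[t_0,t_1]$ with $Z(t_0)=Z_0+\Ii P$ and
\begin{equation}\label{nl}
\|Z\|_X+|P|\lesssim\|Z_0\|_X+e_T .
\end{equation}
Here $P=0$ after blowup. The map $Z_0\mapsto P$ is Lipschitz, and all constants are independent of $T,t_0,t_1$.
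\end{proposition}

\begin{proof}
If $\|Z\|_X$ is small, then \eqref{size} and \eqref{wbounds} give $|n|\le u^\sharp/2$ and $|\psi|\le v^\sharp/2$. For two such pairs, Taylor's formula yields
\[
\rho^3|\Ni(Z)-\Ni(Z')|\lesssim\rho^{\theta-2}\bigl([Z]_\rho+[Z']_\rho\bigr)[Z-Z']_\rho .
\]
Since $\rho^{\theta-2}w\lesssim1$, it follows that
\[
\|(\Ni(Z)-\Ni(Z'),0)\|_Y\lesssim\bigl(\|Z\|_X+\|Z'\|_X\bigr)\|Z-Z'\|_X .
\]
Map $Z$ to the solution given by Proposition~\ref{linear} for the data $(Z_0,F^\sharp+\Ni(Z),g^\sharp)$. By \eqref{small}, this is a contraction of a fixed small ball of $X$ when $\eps_0$ and $T$ are small. The same inequalities give \eqref{nl} and the Lipschitz dependence.

On $[t_0,t_1]$, the resulting density is bounded above and away from zero, and $\nabla v$ is bounded. Parabolic regularity makes the solution classical.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
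We work on $[-T,T]$; translating time by $T$ gives the statement.

\step{1} The blowup solution.
Fix a small $T$. Apply Proposition~\ref{nonlinear} before blowup, with $Z_0=0$, along a sequence $t_1\to0$. The parameters are bounded in the finite-dimensional space $\Pol$, so a subsequence converges to some $P$. By \eqref{nl} and parabolic compactness, the solutions converge to a classical solution $Z^\sharp+Z$ on $[-T,0)$ with
\[
(u_0,v_0)=Z^\sharp(-T)+\Ii P,\qquad|P|\lesssim e_T,\qquad[Z]_\rho\lesssim e_Tw\lesssim e_T\rho^{2-\theta}R^{\delta_*}.
\]
The data are smooth and positive, and $\int u_0=\int\bar u$. The last bound at $t=-T$ shows that $\Ii P\to0$ in $L^p\times W^{1,q}$ as $T\to0$. With \eqref{close2}, this proves \eqref{close}. The same bound and \eqref{locest} prove \eqref{asymp}.

On compact subsets of $\overline\Omega\setminus\{x_1,\dots,x_N\}$, the functions $u$, $1/u$, $v$ and $\nabla v$ remain bounded. Local regularity extends the solution smoothly to $t=0$ there. Since $\max Q=Q(0)=1$, \eqref{asymp} gives the stated growth of the local maxima. The blowup is of type II because $\theta l_i/\kappa>1/k$. Letting $t\to0$ in \eqref{asymp}, and using $Q_\lam\to U_*$, gives the final profile. This proves (i).

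\step{2} Finite codimension.
At the fixed time $-T$, the $X$ norm is equivalent to that of $L^\infty\times W^{1,\infty}$. Repeat Step 1 with a small $Z_0$, using a further subsequence of the same final times. We obtain a parameter $P(Z_0)$ and a solution satisfying \eqref{asymp} with the same blowup set. The uniform Lipschitz bound gives $|P(Z_0)-P|\lesssim\|Z_0\|_X$. Thus (ii) holds with the space $\Ii\Pol$ and $Z_1=\Ii(P(Z_0)-P)$.

\step{3} Continuation.
Assume that all $l_i$ are even. Away from the points $x_i$, the profile $Z^\sharp(t)$ has the same smooth limit as $t\to0$ from either side. Indeed, $\Theta$ is a polynomial in $t$, $\Xi\to0$, and $m(t)$ is continuous by dominated convergence.

The remainder from Step 1 has a smooth limit $Z(0)$ away from these points, and $[Z(0)]_{r_i}\lesssim e_Tr_i^{\sigma_i}$ in $B_i$. For small $t_0>0$, put
\[
Z_0=Z(0)\prod_i\bigl(1-\chi(r_i/\sqrt{t_0})\bigr).
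\]
At time $t_0$ we have $\rho\simeq R\simeq r_i$ on $B_i\cap\operatorname{supp}Z_0$. Hence $\|Z_0\|_X\lesssim e_T$, uniformly in $t_0$. Proposition~\ref{nonlinear} gives solutions on $[t_0,T]$ with $\|Z\|_X\lesssim e_T$.

Let $t_0\to0$. A subsequence converges to a positive classical solution on $(0,T]$ that satisfies \eqref{asymp}. Away from the points $x_i$, formula \eqref{cut} gives equicontinuity up to the initial time. The limit therefore attains $(u,v)(\cdot,0)$ there. The two solutions join to a weak, and hence smooth, solution across $t=0$ away from the points.

Near $x_i$, uniformly for $0<|t|\le T$,
\[
u\lesssim r_i^{-\theta},\qquad u^k|\nabla v|\lesssim r_i^{-1-\theta},\qquad|v|\lesssim r_i^{2-\theta}+|\log r_i| .
\]
These bounds are integrable, and the first lies in $L^p$. Dominated convergence gives $(u,v)\in C([-T,T];L^p\times L^1)$. The mass is thus constant, and the weak formulations on the two sides of $t=0$ add up to the weak formulation on $[-T,T]$. This proves (iii).
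\end{proof}

\appendix
\section{The stationary states}\label{app}

\begin{proof}[Proof of Lemma~\ref{lemQ}]
Consider the radial solution of $\Delta V+G(V)=0$, $V(0)=V'(0)=0$, on the maximal interval where $Q=G(V)$ is defined and positive. There $V'<0$ for $y>0$.

\step{1} Ordering and global existence.
Put $z=V_*-V$ and $\zeta=y^\gamma z$. Convexity of $G$ gives
\[
y^{\gamma+1-d}\bigl(y^{d-1-2\gamma}\zeta'\bigr)'=\Delta z+Ay^{-2}z=G(V)-G(V_*)-G'(V_*)(V-V_*)\ge0 .
\]
Near $0$ we have $z>0$, $z=O(y^{2-\theta}+|\log y|)$ and $z'=O(y^{1-\theta})$. By \eqref{order}, $y^{d-1-2\gamma}\zeta'\to0$ as $y\to0$. Thus $\zeta$ is positive and nondecreasing. In particular $Q<U_*$, that is, $y^2Q^k<A$.

Differentiating $\Delta V_\lam+G(V_\lam)=0$ in $\lam$ gives $\Delta\Lambda+Q^k\Lambda=0$, where
\[
\Lambda=Q^{-k}(\theta Q+yQ'),\qquad\Lambda(0)=\theta .
\]
If $\Lambda$ had a first zero $L$, then $\int_{|y|<L}(|\nabla\Lambda|^2-Q^k\Lambda^2)=0$. This contradicts Hardy's inequality, so $\Lambda>0$. Hence $y^\theta Q$ is increasing. It follows that the solution is global and that (i) holds.

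\step{2} The tail.
In the variable $s=\log y$, the functions $X=y^2Q^k\in(0,A)$ and $Y=-yQ'/Q\in(0,\theta)$ satisfy
\[
\dot X=kX(\theta-Y),\qquad\dot Y=X-(d-2)Y-(k-1)Y^2 .
\]
The function $X$ increases to a positive limit, so $\theta-Y$ is integrable at $+\infty$. Since $\dot Y$ is bounded, $Y\to\theta$. Then $\dot Y$ converges, necessarily to $0$, and therefore $X\to A$.

The linearization at $(A,\theta)$ has trace $-(d+2-2\theta)$ and determinant $2(d-\theta)$. Its eigenvalues are $-\kappa$ and $-(\kappa+\Gamma-\gamma)$. Fix $0<\delta<\min\{1,\theta,\Gamma-\gamma\}$. Variation of constants at this stable node gives
\[
(X-A,Y-\theta)=e^{-\kappa s}\mathbf v+O(e^{-(\kappa+\delta)s}),
\]
where $\mathbf v$ is zero or an eigenvector for $-\kappa$. By the differential equation, this expansion may be differentiated any number of times.

Now $Q=U_*(X/A)^{1/k}$, and $V-V_*=U_*^{1-k}H(Q/U_*)$ by \eqref{Hscale}. This gives (iii) for some real $a$. By Step 1, $a=\lim_{y\to\infty}\zeta(y)>0$. Finally,
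\[
\Lambda=(y\partial_y-2+\theta)(V-V_*)=a\kappa y^{-\gamma}+O(y^{-\gamma-\delta}),
\]
which completes the proof of (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemS}]
We look for $\tilde V=V_*+z$ with
\[
\Delta z+Ar^{-2}z=f(z):=\alpha(V_*+z)-\bigl[G(V_*+z)-U_*-Ar^{-2}z\bigr].
\]
It suffices to solve
\[
z=\frac1{\Gamma-\gamma}\Bigl(r^{-\gamma}\int_0^rs^{\gamma+1}f(z)\,ds-r^{-\Gamma}\int_0^rs^{\Gamma+1}f(z)\,ds\Bigr).
\]
The integral operator maps $O(r^{\delta-\theta})$ to $O(r^{2+\delta-\theta})$. Consider continuous functions on $(0,r_*]$ with $|z|\le r^{2-\theta+\delta}$. For these, \eqref{Hscale} gives
\[
|f(z)|\lesssim|\log r|+r^{2-\theta}+r^{2\delta-\theta}=o(r^{\delta-\theta}),\qquad|f(z_1)-f(z_2)|\lesssim r^{\delta-2}|z_1-z_2| .
\]
For small $r_*$, the right-hand side of the integral equation is therefore a contraction in the norm $\sup r^{\theta-2-\delta}|z|$. The derivative bounds for $z$ follow from the integral formula and the differential equation. Those for $\tilde U=U_*G(U_*^{k-1}z)$ then follow as well.
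\end{proof}

\end{document}
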